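# On the set of all solutions of the inverse scattering problem for Jacobi matrices, and de Branges' ordering theorem for a compact set of real singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scattering data of a Jacobi matrix of Szegő class need not determine it. We describe the set of all Jacobi matrices with given data. The essential spectrum may be an interval, a finite system of intervals, a homogeneous Cantor set, or any regular Parreau–Widom set. The set of solutions is always homeomorphic to a cube $[0,1]^d$, $0\le d\le\infty$, where $d$ is the number of singular points of a matrix function built from the data. In particular, the fibers of the generalized Abel map are cubes, also when the Direct Cauchy Theorem fails.

These results follow from an extension of de Branges' ordering theorem from one singular point to an arbitrary compact set of real singular points. The same method shows that Potapov's multiplicative representation of a real $2\times2$ matrix function with determinant one is unique.

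## Main results

A rapidly decreasing potential is determined by its reflection coefficient, eigenvalues and norming constants. Volberg and Yuditskii [16] extended scattering theory to Jacobi matrices of Szegő class, over a constant or almost periodic background, and found that uniqueness is then lost. They constructed two solutions of each inverse problem and showed that the solution is unique exactly when these two coincide.

Uniqueness was studied further in [7], [9], [5]. In [5] it is shown, for half-line CMV matrices, that an indeterminate problem has infinitely many solutions. Tao and Thiele [13] met the same effect for the nonlinear Fourier transform on $l^2(\mathbb Z)$, isolated the matrix factor responsible for it, and analysed rational data. A similar factor appears for reflectionless matrices in [17]. Here we determine the structure of the set of all solutions, for arbitrary data.

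Let
$$Je_n=p_ne_{n-1}+q_ne_n+p_{n+1}e_{n+1},\qquad p_n>0,\tag{0.1}$$
be a bounded Jacobi matrix on $l^2(\mathbb Z)$. Let $\rho$ be the density of its $2\times2$ spectral measure for the pair $e_{-1},e_0$.

Let $E\subset\mathbb R$ be a regular compact set. Denote by $\mathcal G$ and $\omega$ the Green function and the harmonic measure of $\Omega=\bar{\mathbb C}\setminus E$ with pole at infinity. We assume the *Parreau–Widom condition*: the critical values of $\mathcal G$ have a finite sum. Every homogeneous set satisfies it.

We write $J\in Sz(E)$ if the essential spectrum of $J$ is $E$ and
$$\int_E\log\det\rho\,d\omega>-\infty,\qquad\sum_k\mathcal G(\lambda_k)<\infty,\tag{0.2}$$
where $\lambda_k$ are the eigenvalues outside $E$. This class is larger than the one in [16]: it allows such eigenvalues, and it allows singular spectrum on $E$.

For $u,v\in\mathbb C^2$ put
$$j=\begin{bmatrix}0&1\\-1&0\end{bmatrix},\qquad[u,v]=u^Tjv,\qquad\varphi(u)=\operatorname{Im}(u_1\bar u_2).$$
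A function $f$ is called *real* if $f(\bar z)=\overline{f(z)}$. Inner, outer and Smirnov functions in $\Omega$ are defined on the universal covering. For a character-automorphic function we fix a branch outside the convex hull of $E$, and take values in the gaps from above.

We record a solution of $J\psi=z\psi$ by the vector $Y=(p_0\psi(-1),\psi(0))^T$. For $J\in Sz(E)$, the solutions $\psi_\pm$ that are square summable at $\pm\infty$ have a unique normalization with the following properties (Lemma 2.1).

(a) $Y_\pm$ is real, character-automorphic and of Smirnov class, and its entries have no common inner divisor.

(b) $\varphi(Y_\pm(x+i0))=\pm\frac12$ a.e. on $E$.

(c) The matrix $\Psi$ with columns $Y_+,Y_-$ is positive and diagonal at infinity.

These are the *Jost solutions*. Put $W=\det\Psi$ and $\Pi_J=\Psi(\infty)^{-1}\Psi$. The transmission coefficient is $1/W$. The reflection coefficient $s_+$ and the norming constants $\nu_k$ are defined by
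$$Y_-/W=-i\,\overline{Y_+}+s_+Y_+\ \ \text{on }E+i0,\qquad\nu_k^{-1}=\sum_n|\psi_+(n,\lambda_k)|^2.\tag{0.3}$$
The *scattering data* are $S=(s_+,\alpha_+,\{\lambda_k,\nu_k\})$, where $\alpha_+$ is the character of $Y_+$. Let $\mathcal J(S)$ be the set of all $J\in Sz(E)$ with data $S$, with the topology of entrywise convergence.

**Theorem 0.1.** *Let $S$ be the scattering data of a matrix in $Sz(E)$. The data define two solutions $\check J,\hat J\in\mathcal J(S)$, both absolutely continuous on $E$. Let $\Sigma\subset E$ be the set of singular points of*
$$M=\Pi_{\hat J}\,\Pi_{\check J}^{-1}.\tag{0.4}$$
*If $\Sigma$ consists of $d<\infty$ points, then $\mathcal J(S)$ is homeomorphic to $[0,1]^d$. If $\Sigma$ is infinite, then $\mathcal J(S)$ is homeomorphic to the Hilbert cube $[0,1]^{\mathbb N}$.*

All cases occur. Already for $E=[-2,2]$ and without eigenvalues, $\Sigma$ can be any compact subset of $(-2,2)$. Since $\check J$ and $\hat J$ are absolutely continuous on $E$, the determinate case of [16] is exactly the case $d=0$.

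The reflectionless matrices with spectrum $E$ are the members of $Sz(E)$ with $s_+=0$ and no eigenvalues outside $E$. On them the map $J\mapsto\alpha_+$ is, up to a fixed character, the generalized Abel map. It is one-to-one if the Direct Cauchy Theorem holds [12], and it is not if that theorem fails [17].

**Corollary 0.1.** *For every regular Parreau–Widom set, each fiber of the generalized Abel map is a cube.*

Theorem 0.1 rests on a result about matrix functions. Let $\mathcal P$ be the class of real $2\times2$ functions $M$, holomorphic in $\bar{\mathbb C}$ outside a compact subset of $\mathbb R$, such that
$$M(\infty)=I,\qquad\det M=1,\qquad\varphi(M(z)u)\ge\varphi(u)\quad(\operatorname{Im}z>0,\ u\in\mathbb C^2).$$
Let $\Sigma(M)$ be the set of singular points of $M$. We call $M$ *inner* if $M(x+i0)$ is a real matrix for a.e. $x$. We write $a\le b$ if $a^{-1}b\in\mathcal P$. The set of *divisors*
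$$\mathcal D(M)=\{a\in\mathcal P:\ a\le M\}$$
carries the topology of uniform convergence near infinity. We shall identify $\mathcal J(S)$ with the set of divisors of (0.4).

**Theorem 0.2.** *Let $M\in\mathcal P$ be inner. If $\Sigma(M)$ consists of $d<\infty$ points, then $\mathcal D(M)$ is homeomorphic to $[0,1]^d$. Otherwise it is homeomorphic to the Hilbert cube.*

If $\Sigma(M)=\{x\}$, then $M$ is an entire function of $1/(x-z)$, and de Branges' theorem [2] says that its divisors form one chain. The ordering theorems in [1] also produce chains. With several singular points the divisors are no longer comparable.

We use Potapov's theorem ([11]; see also [4, Theorem 6.1]). It states that every $M\in\mathcal P$ equals $M_T$, where
$$\frac d{dt}M_t(z)=M_t(z)\frac{H(t)j}{\theta(t)-z},\qquad M_0=I,\qquad0\le t\le T.\tag{0.5}$$
Here $\theta$ is bounded and nondecreasing, $H\ge0$, and $\operatorname{tr}H=1$. One may take $H$ real, because its imaginary part contributes only a scalar factor, which equals $1$ since $\det M=1$.

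**Theorem 0.3.** *For every $M\in\mathcal P$, inner or not, the function $\theta$ and the real Hamiltonian $H$ in (0.5) are unique almost everywhere.*

The main new tool is Theorem 3.1. It says that two divisors which differ only over an interval $\Delta$ are comparable up to an error, and the error is essentially additive in $\Delta$. The argument with two tracts in its proof goes back to de Branges.

For finite $d$ we obtain explicit coordinates, (4.3). For infinite $d$ the same formula gives finite-dimensional cubes onto which the whole set retracts by arbitrarily small deformations. The homeomorphism with the Hilbert cube then comes from Toruńczyk's theorem and is not explicit.

## In the Potapov class

Throughout, $y=\operatorname{Im}z$. For a real function $R$ with $\det R=1$ and $R(\infty)=I$, write
$$R(z)=I-z^{-1}\mathfrak m(R)j+O(z^{-2}),\qquad\tau(R)=\operatorname{tr}\mathfrak m(R).$$
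The matrix $\mathfrak m(R)$ is real and symmetric, and it is additive under multiplication. In (0.5) we have $\mathfrak m(M)=\int H\,dt\ge0$ and $\tau(M)=T$. Hence $\tau$ is strictly increasing on $\mathcal D(M)$.

Differentiate in $t$ and use $jM_t^{-1}=M_t^Tj$. This gives
$$M(z)M(w)^{-1}-I=(z-w)\int_0^T\frac{M_t(z)HM_t(w)^T}{(\theta-z)(\theta-w)}\,dt\ j.\tag{1.1}$$
Similarly, with $u_t=M_t(z)^{-1}M(z)u$ and $v_t=M_t(w)^{-1}M(w)v$,
$$\frac{[M(z)u,\overline{M(w)v}]-[u,\bar v]}{z-\bar w}=\int_0^T\frac{\langle Hju_t,jv_t\rangle}{(\theta-z)(\theta-\bar w)}\,dt.\tag{1.2}$$
Neither identity uses the monotonicity of $\theta$. Put
$$k(z)=\operatorname{tr}\frac{(M(z)M(\bar z)^{-1}-I)j^{-1}}{z-\bar z}=\int_0^T\frac{\|M_t(z)H^{1/2}\|_{HS}^2}{|\theta-z|^2}\,dt\le\frac{\|M(z)\|^2}{|y|}.$$

**Lemma 1.1.** *Let $a\le b$ belong to $\mathcal D(M)$. For nonreal $z,w$,*
$$\|a(z)a(w)^{-1}-I\|\le|z-w|\sqrt{k(z)k(w)},\tag{1.3}$$
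$$\|b(z)-a(z)\|\le\sqrt{(\tau(b)-\tau(a))k(z)}.\tag{1.4}$$
*Moreover, $\Sigma(a)\subset\Sigma(M)$, the values of $\theta$ lie in $\Sigma(M)$ a.e., and*
$$\|M(z)\|\le\exp\{\tau(M)/\operatorname{dist}(z,\Sigma(M))\}.\tag{1.5}$$
*The set $\mathcal D(M)$ is compact. If $M$ is inner, so are its divisors.*

*Proof.* Join the representations of $a$, $a^{-1}b$ and $b^{-1}M$ into one representation of $M$, with a nonmonotone $\theta$. The Cauchy–Schwarz inequality in (1.1) and (0.5) gives (1.3) and (1.4).

Near a real point outside $\Sigma(M)$ the function $k$ is bounded. So $a$ is bounded there and $a(z)-a(\bar z)=O(y)$. By Morera's theorem $a$ is holomorphic there.

Suppose that on $[t_1,t_2]$ the values of $\theta$ lie in a closed interval disjoint from $\Sigma(M)$. Then $M_{t_1}^{-1}M_{t_2}$ has no singular points, so $t_1=t_2$. This proves the claim on $\theta$, and (1.5) and compactness follow.

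Functions in $\mathcal P$ have boundary values a.e., by (1.6) below. If $M(x+i0)$ preserves $\varphi$, so do both of its factors. A matrix with determinant one that preserves $\varphi$ is real. ∎

Let $\xi=(i,1)^T$, so that $\varphi(\xi)=1$ and $\varphi(\bar\xi)=-1$. Put
$$A(z)=[M(z)\xi,\bar\xi],\qquad P(z)=\log|A(z)|,\qquad y>0.$$
Write $M\xi=m_{11}\xi+m_{21}\bar\xi$ and $M\bar\xi=m_{12}\xi+m_{22}\bar\xi$. Then $A=2im_{11}$. The inequalities $\varphi(M\xi)\ge1$ and $\varphi(M^{-1}\bar\xi)\le-1$ give $|m_{21}|^2,|m_{12}|^2\le|m_{11}|^2-1$. Since $\det M=1$, also $|m_{22}|\le|m_{11}|$. Therefore
$$\max(2,\|M\|)\le|A|\le2\|M\|.\tag{1.6}$$

Thus $P$ is a positive harmonic function, bounded near infinity. It is the sum of the Poisson integral $P_0\ge\log2$ of a function in $L^1+L^\infty$ and the Poisson integral of a finite singular measure $\mu$.

We often use the following remark and call it *averaging*. Let $F$ be real and holomorphic in $r<|z-x|<3r$, where $x\in\mathbb R$. Suppose that $\|F\|\le(r/y)^pe^u$ in the upper half of this annulus, with $u\ge0$. By subharmonicity, on each smaller annulus $\log\|F\|$ is at most a constant times $1+\operatorname{mean}u$. If $u$ is harmonic and positive in the whole upper half-plane, its area mean is at most $Cu(x+ir)$.

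**Lemma 1.2.** *Let $P(x+iy)$ be bounded as $y\downarrow0$. Let $a,b\in\mathcal D(M)$ be $o(y^{-1/2})$ at $x+iy$. If $a^{-1}b$ is holomorphic in a punctured neighborhood of $x$, then it is holomorphic at $x$.*

*Proof.* By (1.4) and (1.6), $\|a^{-1}b\|\le Ce^{2P}/y$ near $x$. By averaging, $a^{-1}b$ has at most a simple pole at $x$. It is $o(1/y)$ on the vertical line, so the residue vanishes. ∎

For an inner $M$, call $x\in\mathbb R$ *good* if $M$ has a finite real nontangential limit at $x$. Almost every point is good. At a good point $yk(z)\to0$ nontangentially. Hence, by (1.4), Lemma 1.2 applies there to all $a,b\in\mathcal D(M)$.

## From scattering data to divisors

We use the following facts about regular Parreau–Widom sets ([12]; see also [3], [17]).

- Harmonic measure is equivalent to Lebesgue measure on $E$, and $\log(d\omega/dx)\in L^1(\omega)$. Boundary values on the covering correspond to the values at $x\pm i0$.
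- Let $F\not\equiv0$ be real and meromorphic in $\Omega$, with $\operatorname{Im}F\ge0$ for $y>0$. Suppose its finite poles satisfy $\sum\mathcal G(\lambda)<\infty$. Then $F$ is an outer function times a quotient of Blaschke products. This is the Sodin–Yuditskii theorem.

The first lemma is the construction of [16, Section 2] in our normalization.

**Lemma 2.1.** *Jost solutions exist and are unique. The functions $\psi_\pm(0,\cdot)$ and $W$ have no singular inner factors. The data $S$ determine $W$ and the constants $c_k$ in the relation $Y_-(\lambda_k)=c_kY_+(\lambda_k)$.*

*Proof.* Put $w_\pm=p_0\psi_\pm(-1)/\psi_\pm(0)$. The functions $\pm w_\pm$ are Herglotz functions, with $w_+\sim z$ and $w_-\sim p_0^2/z$ at infinity. They determine $J$. The resolvent has the entries
$$(J-z)^{-1}_{mn}=-\psi_-(m)\psi_+(n)/W,\qquad m\le n.\tag{2.1}$$
In particular, its $(0,0)$ entry is $-1/(w_+-w_-)$. The Sodin–Yuditskii theorem applies to this entry. It then applies to $\pm w_\pm$, whose poles are among the zeros of the entry.

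Taking imaginary parts in (2.1), we get, for any Jacobi matrix,
$$(2\pi p_0)^2\det\rho=\frac{4\operatorname{Im}w_+\,|\operatorname{Im}w_-|}{|w_+-w_-|^2}.$$
At a.e. point where this is positive, normalize the solutions by (b) and define $s_+$ by (0.3). The same computation gives
$$\begin{aligned}&(2\pi p_0)^2\det\rho=|W|^{-2}=1-|s_+|^2,\\&\pi\rho_{mn}=\operatorname{Re}\{\psi_+(m)\overline{\psi_+(n)}+is_+\psi_+(m)\psi_+(n)\}.\end{aligned}\tag{2.2}$$

By (0.2), $\log|\operatorname{Im}w_\pm|\in L^1(\omega)$. Take for $\psi_\pm(0,\cdot)$ the outer function with modulus $|2\operatorname{Im}w_\pm|^{-1/2}$, multiplied by the Blaschke product over the poles of $w_\pm$. With the appropriate constant factors this gives (a)–(c), and no other choice does. The vectors $Y_\pm$ never vanish in $\Omega$.

The function $W=\psi_+(0)\psi_-(0)(w_+-w_-)$ has no singular inner factor. Its zeros are the simple zeros $\lambda_k$, and $W(\infty)>0$. So (2.2) determines it. The residue of (2.1) at $\lambda_k$ gives $c_k=\nu_kW'(\lambda_k)\overline{\psi_+}/\psi_+$. The last quotient is constant in each gap and is a value of $\alpha_+$. ∎

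The data defined from the left are therefore equivalent to $S$. Thus the reflection $n\mapsto-n-1$ maps $\mathcal J(S)$ onto another set of the same kind. It interchanges the two Jost solutions and changes the sign of $\varphi$.

**Lemma 2.2.** *For $J,\tilde J\in\mathcal J(S)$, the function $R=\tilde\Psi\Psi^{-1}$ is real, single-valued and holomorphic in $\Omega$. It has determinant one, and $R(x+i0)$ is a real matrix a.e.*

*Proof.* We have
$$R=W^{-1}(\tilde Y_-Y_+^T-\tilde Y_+Y_-^T)j.\tag{2.3}$$
The characters cancel, and the expression in parentheses vanishes at each $\lambda_k$. By (0.3), on $E+i0$ the matrix $R$ sends $Y_+$ to $\tilde Y_+$ and $\overline{Y_+}$ to $\overline{\tilde Y_+}$. Hence it is real there. ∎

Let $L^2_S$ be the space of functions on $E\pm i0$ and on $\{\lambda_k\}$ with the norm
$$\|f\|^2=\frac1{2\pi}\int_E\{|f_+|^2+|f_-|^2+2\operatorname{Re}(is_+f_+\overline{f_-})\}\,dx+\sum_k\nu_k|f(\lambda_k)|^2,$$
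where $f_\pm(x)=f(x\pm i0)$. The integrand equals
$$|f_+/W|^2+|-if_-+s_+f_+|^2,\tag{2.4}$$
and it also dominates $|f_-/W|^2$.

By (2.2) and the spectral theorem, each $J\in\mathcal J(S)$ defines a partial isometry
$$\mathcal F:l^2(\mathbb Z)\to L^2_S,\qquad\mathcal Fe_n=\psi_+(n,\cdot),\qquad\mathcal FJ=z\mathcal F.$$
It is onto, because the solutions $\psi_+(\cdot,x\pm i0)$ are independent. Its kernel is the singular spectral subspace over $E$.

Let $\mathcal H_n\subset L^2_S$ consist of the functions with character $\alpha_+$ that are $O(z^{-n-1})$ at infinity and are of Smirnov class apart from a possible pole there. Since $\log(|W|^{-2}dx/d\omega)\in L^1(\omega)$, multiplication by a fixed outer function and removal of the pole embed $\mathcal H_n$ continuously in $H^2$ of the covering disk. So $\mathcal H_n$ is closed, and point evaluations on it are continuous.

**Lemma 2.3.** *There is $\hat J\in\mathcal J(S)$ whose transform $\hat{\mathcal F}$ is unitary and maps $l^2(\{m\ge n\})$ onto $\mathcal H_n$ for every $n$.*

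*Proof.* Fix $J\in\mathcal J(S)$. Then $\psi_+(n,\cdot)\in\mathcal H_n\setminus\mathcal H_{n+1}$. So $\mathcal H_{n+1}$ has codimension one in $\mathcal H_n$. The union of these spaces is dense, and their intersection is trivial.

Choose unit vectors $\phi_n\in\mathcal H_n\ominus\mathcal H_{n+1}$ with positive leading coefficients at infinity. They form an orthonormal basis. They are real, since $f\mapsto\overline{f(\bar z)}$ preserves the norm and each $\mathcal H_n$. Since $z\mathcal H_n\subset\mathcal H_{n-1}$, multiplication by $z$ is a Jacobi matrix $\hat J$ in this basis.

The spectrum of $\hat J$ consists of the points $\lambda_k$ and of $E$, where it is absolutely continuous of multiplicity two. Hence $\det\hat\rho>0$ a.e. on $E$. The definition of the norm gives
$$\pi\hat\rho_{mn}=\operatorname{Re}\{\phi_m\overline{\phi_n}+is_+\phi_m\phi_n\}.$$
By continuity of point evaluations, $\{\phi_n(z)\}$ is square summable at $+\infty$. So on $E+i0$ it is $\Theta$ times a Weyl solution normalized by (b), with a scalar $\Theta(x)$. This solution and its conjugate are independent. Comparison with (2.2) therefore gives
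$$|\Theta|=1,\qquad\hat s_+=\Theta^2s_+.$$

It follows that $\hat J\in Sz(E)$. Taking its Jost solution, we obtain $\phi_n=\Theta\hat\psi_+(n,\cdot)$ with an inner function $\Theta$. This function divides every element of $\mathcal H_{-1}$, including both entries of $Y_+$. Hence $\Theta=1$.

Thus $\hat J$ has reflection coefficient $s_+$ and character $\alpha_+$. Parseval's identity for the indicator of $\lambda_k$ shows that its norming constants are $\nu_k$. ∎

**Lemma 2.4.** *For every $J\in\mathcal J(S)$, $y>0$ and $c\in\mathbb C^2$, we have $\varphi(\hat\Psi c)\ge\varphi(\Psi c)$.*

*Proof.* The operator $U=\hat{\mathcal F}^{-1}\mathcal F$ is a contraction with real entries. It satisfies $UJ=\hat JU$, and $U_{mn}=0$ for $m<n$. In particular $p_0U_{-1,-1}=\hat p_0U_{00}$.

We claim that at nonreal points
$$\psi_+(n)=\sum_{m\ge n}U_{mn}\hat\psi_+(m),\qquad\hat\psi_-(m)=\sum_{n\le m}U_{mn}\psi_-(n).\tag{2.5}$$
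The first identity is $\mathcal F=\hat{\mathcal F}U$. Since $\mathcal F\mathcal F^*=I$, we also have $\hat{\mathcal F}=\mathcal FU^*$. By (0.3) and (2.4), this gives the second identity on $E\pm i0$, with convergence in $L^2(|W|^{-2}dx)$. The embedding in $H^2$ carries it inside.

Let $P_\pm$ be the projections onto $n\ge0$ and $n<0$. For $c=(c_+,c_-)^T$ put $X=c_+P_+\hat\psi_+$ and $Z=c_-P_-\psi_-$. Then
$$\begin{aligned}(\hat J-z)X&=c_+\hat p_0\{\hat\psi_+(0)e_{-1}-\hat\psi_+(-1)e_0\},\\(J-z)Z&=c_-p_0\{\psi_-(-1)e_0-\psi_-(0)e_{-1}\}.\end{aligned}$$
Substitute these in $\langle\hat JX,UZ\rangle=\langle X,UJZ\rangle$ and use (2.5). The terms containing $U_{00}$ and $U_{-1,-1}$ cancel, and we get
$$2iy\langle X,UZ\rangle=c_+\bar c_-\{[\hat Y_+,\overline{\hat Y_-}]-[Y_+,\overline{Y_-}]\}.$$

Green's formula gives $\varphi(Y_\pm)=\pm y\|P_\pm\psi_\pm\|^2$. Also $\varphi(u+v)=\varphi(u)+\varphi(v)+\operatorname{Im}[u,\bar v]$. Therefore, with $V=Z-P_+U^*X$,
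$$\begin{aligned}\frac{\varphi(\hat\Psi c)-\varphi(\Psi c)}y&=\|X\|^2-\|P_+U^*X\|^2+\|Z\|^2-\|P_-UZ\|^2+2\operatorname{Re}\langle X,UZ\rangle\\&=\|V\|^2-\|UV\|^2+\|X+P_+UV\|^2\ge0.\qquad∎\end{aligned}$$

Applying Lemmas 2.3 and 2.4 after the reflection, we obtain $\check J\in\mathcal J(S)$ with $\varphi(\Psi c)\ge\varphi(\check\Psi c)$ for all $J\in\mathcal J(S)$.

**Theorem 2.1.** *The function (0.4) is an inner function of class $\mathcal P$. The map $J\mapsto a_J=\Pi_{\hat J}\Pi_J^{-1}$ is a homeomorphism of $\mathcal J(S)$ onto $\mathcal D(M)$.*

*Proof.* Multiplication by $\Psi(\infty)^{-1}$ divides $\varphi$ by $W(\infty)$, which is the same for all solutions. So Lemmas 2.2 and 2.4 show that $a_J$ and $a_J^{-1}M$ are inner functions in $\mathcal P$.

The matrix $\Pi_J$ determines $w_\pm$ up to a common positive factor. The condition $w_+\sim z$ fixes this factor. Hence the map is injective.

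Now let $a\in\mathcal D(M)$. By Lemma 1.1, $a$ is inner and holomorphic in $\Omega$. Put
$$\Pi=a^{-1}\Pi_{\hat J}=(a^{-1}M)\Pi_{\check J}.$$
For $y>0$ the second expression shows that $\varphi$ is positive on the first column. The first expression shows that $\varphi$ is negative on the second column. Also $\Pi(\infty)=I$.

So there is a unique positive diagonal matrix $D$, with $\det D=W(\infty)$, such that the ratios of the entries in the columns of $\Psi=D\Pi$ are the functions $w_\pm$ of a Jacobi matrix $J$. This matrix depends continuously on $a$.

The function $\Psi\hat\Psi^{-1}$ has all the properties listed in Lemma 2.2. Hence $\Psi$ inherits from $\hat\Psi$ the condition (b), the first relation in (0.3), the determinant $W$, the characters and the constants $c_k$. By (2.1) and (2.2), $J\in Sz(E)$.

It remains to show that the columns of $\Psi$ are the Jost vectors $Y_\pm$ of $J$. They equal $\Theta_\pm Y_\pm$, where $\Theta_\pm$ are holomorphic, have no zeros, and are unimodular on the boundary. By (1.2) for $a$ and Green's formula, the kernel
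$$\sum_{n\ge0}\hat\psi_+(n,z)\overline{\hat\psi_+(n,w)}-\Theta_+(z)\overline{\Theta_+(w)}\sum_{n\ge0}\psi_+(n,z)\overline{\psi_+(n,w)}$$
is positive definite. The first sum is the reproducing kernel of $\mathcal H_0$. Therefore $\Theta_+\psi_+(0,\cdot)\in\mathcal H_0$.

Since $\psi_+(0,\cdot)$ has no singular inner factor, $\Theta_+$ is a singular inner function. By reflection, so is $\Theta_-$. Both divide $W$, which has no singular inner factor. Hence $\Theta_\pm=1$, so $J\in\mathcal J(S)$ and $a_J=a$.

Thus $a\mapsto J$ is a continuous bijection from a compact space, and so a homeomorphism. ∎

Theorem 0.1 now follows from Theorem 0.2, which we prove in the last two sections.

**Example.** Let $E=[-2,2]$ and $z=\zeta+1/\zeta$, $|\zeta|<1$. Given a compact set $K\subset(-2,2)$, choose a singular measure $\sigma$ with support $K$ and small mass. For a splitting $\sigma=\sigma_1+\sigma_2$ into positive measures, put $n_i(z)=\int(x-z)^{-1}d\sigma_i$ and
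$$\Psi=\frac1{\sqrt{1-\zeta^2}}\begin{bmatrix}1+\zeta n_1&\zeta/2-2n_2\\\zeta&2\end{bmatrix}.$$
Such splittings are familiar from the theory of reflectionless matrices [10].

The columns of $\Psi$ are the Jost vectors of a matrix in $Sz(E)$ with no eigenvalues outside $E$. Different splittings give the same data. The two extreme splittings show that $K\subset\Sigma$.

Conversely, let $\tilde J$ be any solution with these data. Then $\sqrt{1-\zeta^2}\,\tilde Y_\pm/W\in H^2$. By (2.3), $(1-\zeta^2)R$ is locally in $H^2$ near the points of the circle that lie over $E\setminus K$. Since $R$ is real on the circle, it continues across these points, with at most simple poles at $\zeta=\pm1$. The symmetry $R(1/\zeta)=R(\zeta)$ excludes simple poles there. Hence $\Sigma=K$.

## The ordering inequality

We use the Carleman–Tsuji estimate [15, Theorem III.67]. Let $u\ge0$ be continuous and subharmonic for $|\lambda|\le T$. Let $\vartheta(t)$ be the angular measure of $\{|\lambda|=t,\ u>0\}$, with $\vartheta(t)=\infty$ if this set is the whole circle. Then for $|\lambda_0|\le t_0<T/4$,
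$$u(\lambda_0)\le C\max u\cdot\exp\Big\{-\pi\int_{2t_0}^{T/2}\frac{dt}{t\vartheta(t)}\Big\}.$$

**Lemma 3.1.** *Let $\phi_\pm$ be holomorphic for $|\lambda|\le T$, and let*
$$\min_\pm|\phi_\pm(\lambda)|\le K/|\operatorname{Im}\lambda|,\qquad\log|\phi_\pm|\le L_\pm,\qquad L_\pm\ge1.$$
*Suppose that $\max_{|\lambda|\le t_0}|\phi_\pm|\ge\eta$ for both signs, where $t_0<T/4$. Then $L_+L_-\ge c(K,t_0,\eta)\,T^2$.*

*Proof.* Apply the estimate to $u_\pm=\log^+(2|\phi_\pm|/\eta)$. The sets $\{u_\pm>0\}$ meet only in a fixed horizontal strip. So either $\vartheta_++\vartheta_-\le2\pi+C/t$, or one of these numbers is infinite and the other is at most $C/t$. In both cases $\pi/\vartheta_++\pi/\vartheta_-\ge2-C/t$. Now multiply the two estimates. ∎

**Lemma 3.2.** *Let $\gamma$ be a Herglotz function. Let $g(z)=\int(x-z)^{-1}d\sigma$, where $\sigma\ge0$ has finite mass $\kappa$, and suppose $\operatorname{Im}g\le2\operatorname{Im}\gamma$. Let $f_\pm$ be real and holomorphic for $|z|>\delta$, with $f_\pm=-\kappa/z+O(z^{-2})$. Assume that for $y>0$ the functions*
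$$F_\pm=\gamma-g+f_\pm\qquad\text{satisfy}\qquad F_+F_-=\gamma^2.$$
*Let $L_\pm-1$ be the mean of $\log^+|F_\pm/\gamma|$ over $\{\delta<|z|<3\delta,\ y>0\}$. Put $D=f_+-f_-$. If $r>\delta$ and $\max_{|z|=r}|D|=|\gamma(ir)|$, then*
$$r\le C\delta\sqrt{L_+L_-}$$
*with an absolute constant $C$.*

*Proof.* By scaling we may assume that $r=1$ and $|\gamma(i)|=1$. If the lemma fails, there is a sequence of such data with $\delta^2L_+L_-\to0$. In particular $\delta\to0$.

*Step 1: uniform bounds.* By the Herglotz representation, $|\gamma|$, $1/|\gamma|$ and $|g-\operatorname{Re}g(i)|$ are at most $C/y$ for $|z|\le3$. Also
$$\min_\pm|F_\pm|\le|\gamma|,\qquad\max_\pm|F_\pm|\le|\gamma|+|D|.\tag{3.1}$$
Since $|D|\le1$ for $|z|\ge1$, averaging shows that $f_\pm-\operatorname{Re}g(i)$ is bounded on $|z|=2$. By the maximum principle, $\operatorname{Re}g(i)$ and $\kappa$ are bounded, and $|f_\pm|\le C/|z|$ for $|z|\ge2$. Consequently
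$$|f_\pm|\le Cy^{-1}\max(1,|F_\pm/\gamma|),\qquad|z|>\delta,\ y>0.\tag{3.2}$$

*Step 2: one of the functions tends to a simple pole.* Put $\phi_\pm(\lambda)=z^2f_\pm(z)+\kappa z$, where $z=1/\lambda$. These functions are holomorphic for $|\lambda|<1/\delta$. By (3.1) and (3.2), $\min|\phi_\pm|\le C/|\operatorname{Im}\lambda|$. By (3.2) and averaging, $\log|\phi_\pm|\le CL_\pm$ for $|\lambda|\le1/(2\delta)$.

By Lemma 3.1, for each fixed $t_0$ the smaller of the two maxima over $|\lambda|\le t_0$ tends to zero. So along a subsequence one of the functions, say $\phi_-$, tends to zero locally uniformly in $\mathbb C$.

*Step 3: passage to the limit.* Fix $0<r_1<1/2$. For $|z|>r_1$ the functions $f_-$ are eventually uniformly bounded. Hence
$$C(r_1)+\log|\gamma+i|+\log|g+i|-\log|F_-|$$
is a positive harmonic function in $\{|z|>r_1,\ y>0\}$. It is bounded at $i$, because $|F_-(i)|=1/|F_+(i)|\ge1/2$. So its area integrals over bounded parts of $\{|z|\ge2r_1,\ y>0\}$ are uniformly bounded.

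The same is then true of $\log^+|D|$, since $D=\gamma^2/F_--F_-$. By subharmonicity, the functions $D$ form a normal family in $\bar{\mathbb C}\setminus\{0\}$.

Pass to limits along a subsequence and keep the same letters. The limit $\gamma$ is a Herglotz function or a nonzero real constant. The limit $g$ is the Cauchy transform of a measure $\sigma\ge0$ of mass at most $\kappa$. Moreover
$$F_-=\gamma-g-\kappa/z,\qquad D=(\gamma^2-F_-^2)/F_-.$$
The limit $D$ is holomorphic outside the origin, is $O(z^{-2})$ at infinity, and satisfies $\max_{|z|=1}|D|=1$.

*Step 4: contradiction.* If $\sigma(\{0\})=\kappa$, then $g=-\kappa/z$. So $F_-=\gamma$ and $D=0$, which is false.

Otherwise $zF_-(z)$ tends to a strictly negative number as $z=iy\to0$. Then $zD(z)$ is bounded on the imaginary axis. It is an entire function of $1/z$, of bounded characteristic in both half-planes.

By Krein's theorem [8, Lecture 16], such a function has finite exponential type, equal to its type along the imaginary axis. Here that type is zero. A function of zero type that is bounded on a line is constant. As $zD(z)$ vanishes at infinity, we again get $D=0$. ∎

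For a closed interval $\Delta$ with center $x_\Delta$, put $z_\Delta=x_\Delta+i|\Delta|$.

**Theorem 3.1.** *Let $M\in\mathcal P$, and let $a,b\in\mathcal D(M)$ satisfy $\tau(a)=\tau(b)$. Suppose that $R=a^{-1}b$ is holomorphic outside $\Delta$. Then for every $\eta>0$,*
$$\|\mathfrak m(b)-\mathfrak m(a)\|\le C_\eta|\Delta|P_0(z_\Delta)+\eta\,\mu(\Delta),\tag{3.3}$$
*where $C_\eta$ depends only on $\eta$.*

*Proof.* Let $x_\Delta=0$. The symmetric matrix $\mathfrak m(R)$ has trace zero. Conjugation by a rotation preserves $\mathcal P$ and $A$, so we may assume that $\mathfrak m(R)_{22}=0$. This means
$$R_{21}=O(z^{-2}).\tag{3.4}$$

*Step 1: scalar functions.* For $y>0$ put $u^a=a^{-1}M\xi$ and $v^a=a^{-1}\bar\xi$, and likewise for $b$. Then
$$\varphi(u^a)\ge1,\quad\varphi(v^a)\le-1,\quad[u^a,v^a]=A,\quad u^a=Ru^b,\quad v^a=Rv^b.$$
Put $w_+^a=u_1^a/u_2^a$ and $w_-^a=v_1^a/v_2^a$. Then $\pm w_\pm^a$ and
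$$G_a=-u_2^av_2^a/A=-1/(w_+^a-w_-^a)$$
are Herglotz functions. Estimating $|w_+^a-w_-^a|$ from below by its imaginary part, we get
$$|A|\ge|u_2^a/v_2^a|+|v_2^a/u_2^a|.\tag{3.5}$$

Let $\gamma=\sqrt{G_aG_b}$ be the Herglotz square root. It satisfies $\operatorname{Im}\gamma\ge\sqrt{\operatorname{Im}G_a\operatorname{Im}G_b}$ and $\gamma(\infty)=i/2$. Put
$$F_+=-u_2^av_2^b/A,\qquad F_-=-v_2^au_2^b/A.$$
Then $F_+F_-=\gamma^2$ and $F_--F_+=R_{21}$. Write $F_\pm=\gamma e^{\pm h}$. By (3.5), $|\operatorname{Re}h|\le P$.

*Step 2: the hypotheses of Lemma 3.2.* Consider the symmetric matrix
$$\mathbb G=-\frac{u^b(v^b)^T+v^b(u^b)^T}{2A}.$$
For every nonzero real vector $c$ the function $c^T\mathbb Gc$ is Herglotz, for the same reason as $G_b$. So $\mathbb G$ is a matrix Herglotz function with a real matrix measure $\Lambda$. Let $e=(0,1)^T$ and $c(z)=R(z)^Te$. Then
$$G_b=e^T\mathbb Ge,\qquad G_a=c^T\mathbb Gc,\qquad F_\pm=c^T\mathbb Ge\mp\tfrac12R_{21}.$$

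The vector $c(z)$ is real and holomorphic outside $\Delta$. So on $\mathbb R\setminus\Delta$ the measure of $G_a$ is $c^Td\Lambda\,c$. Let $\gamma_0$ be the Herglotz integral of the signed measure $c^Td\Lambda\,e$, restricted to $\mathbb R\setminus\Delta$. By the Cauchy–Schwarz inequality,
$$|\operatorname{Im}\gamma_0|\le\sqrt{\operatorname{Im}G_a\operatorname{Im}G_b}\le\operatorname{Im}\gamma.$$

The functions $f_\pm=F_\pm-\gamma_0$ continue across $\mathbb R\setminus\Delta$ as real functions. Their imaginary parts are bounded near infinity, so they are holomorphic there. Choose the real constant in $\gamma_0$ so that $f_\pm(\infty)=0$.

Put $g=\gamma-\gamma_0$. Then $0\le\operatorname{Im}g\le2\operatorname{Im}\gamma$ and $F_\pm=\gamma-g+f_\pm$. By (3.4), $\gamma-F_\pm=O(z^{-2})$. So $g$, $f_+$ and $f_-$ have the same leading term $-\kappa/z$. Hence $g$ is the Cauchy transform of a positive measure of mass $\kappa$. Lemma 3.2 therefore applies with any $\delta\ge|\Delta|$, and $D=-R_{21}$.

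*Step 3: a bound for $\mathfrak m(R)$.* The inequality $\max_{|z|=r}|D|<|\gamma(ir)|$ holds for large $r$. By Lemma 3.2 and continuity, it holds for $r=C\delta\sqrt{L_+L_-}$ with a suitable absolute $C$. For this $r$, (3.1) gives
$$|e^{\pm h}|\le1+|D/\gamma|\le Cr/y,\qquad r<|z|<3r.$$
Now
$$R=\pm V_a\begin{bmatrix}e^h&0\\0&e^{-h}\end{bmatrix}V_b^{-1},\qquad V_a=\frac1{\sqrt{w_+^a-w_-^a}}\begin{bmatrix}w_+^a&w_-^a\\1&1\end{bmatrix}.$$

Left multiplication of $V_a$ by a constant upper triangular $B_a\in SL_2(\mathbb R)$ applies an increasing affine map to $w_\pm^a$. Choose this map so that afterwards $\operatorname{Re}w_+^a(ir)=0$ and $|w_+^a-w_-^a|(ir)=1$. The Herglotz bounds then give $\|B_aV_a\|\le C(r/y)^{3/2}$ in the half-annulus. Choose $B_b$ in the same way.

Thus $\|B_aRB_b^{-1}\|\le C(r/y)^4$ in the half-annulus. By averaging and the maximum principle, this function is bounded for $|z|\ge2r$, including $z=\infty$. Multiplying it by the inverse of its value at infinity, we see that $B_bRB_b^{-1}$ is bounded there too. Cauchy's estimate gives $\|B_b\mathfrak m(R)jB_b^{-1}\|\le Cr$. Since $\mathfrak m(R)$ is symmetric with trace zero,
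$$\|\mathfrak m(R)\|=|\det\mathfrak m(R)|^{1/2}\le C\delta\sqrt{L_+L_-}.\tag{3.6}$$

*Step 4: the means $L_\pm$.* Since $|\operatorname{Re}h|\le P$, the function $\operatorname{Re}h$ is the Poisson integral of a real measure. The absolutely continuous part contributes at most $P_0$ in modulus. The singular part $\mu'$ satisfies $|\mu'|\le\mu$.

Near a real point outside $\Delta$, (3.1) gives $|\operatorname{Re}h|\le C+\log|i-1/\gamma|$. The function $i-1/\gamma$ is outer. Hence $\mu'$ is carried by $\Delta$.

Take $\delta=K|\Delta|$ with $K\ge1$. For $\delta<|z|<3\delta$, the Poisson integral of $\mu'$ equals
$$\frac{\mu'(\Delta)\,y}{\pi|z|^2}+O\Big(\frac{\mu(\Delta)}{K\delta}\Big).$$
The main term has one sign. Put $q=\delta P_0(i\delta)$. Both numbers $\delta L_\pm$ are at most $C(q+\mu(\Delta))$, and one of them is at most $C(q+\mu(\Delta)/K)$. By (3.6),
$$\|\mathfrak m(R)\|\le C\{K^{1/2}q+K^{-1/2}\mu(\Delta)\}.$$
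Harnack's inequality gives $q\le K^2|\Delta|P_0(z_\Delta)$. Choosing $K$ large, we obtain (3.3). ∎

We now pass from $\mathfrak m(a)$ to the function $a$ itself. Fix $r_0$ with $\Sigma(M)\subset(-r_0+1,r_0-1)$, and consider only intervals in $[-r_0,r_0]$. From now on constants may depend on $M$. On $\mathcal D(M)$ we use the metric
$$\operatorname{dist}(a,b)=\max_{|z|=r_0+1}\|a(z)-b(z)\|.$$
Let $\operatorname{osc}(\Delta)$ be the supremum of $\operatorname{dist}(a,b)$ over all $a,b,c,c'\in\mathcal D(M)$ such that
$$c\le a\le c',\qquad c\le b\le c',\qquad\tau(a)=\tau(b),\qquad\Sigma(c^{-1}c')\subset\Delta.\tag{3.7}$$

**Lemma 3.3.** *Under (3.7), with $N=c^{-1}c'$,*
$$\operatorname{dist}(a,b)\le C\{|\Delta|\tau(N)+\sqrt{\det\mathfrak m(N)}\}.\tag{3.8}$$
*Moreover, for every $\eta>0$,*
$$\operatorname{osc}(\Delta)\le C_\eta|\Delta|P_0(z_\Delta)+\eta\,\mu(\Delta).\tag{3.9}$$
*In particular, $\operatorname{osc}(\Delta)\to0$ uniformly as $|\Delta|\to0$.*

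*Proof.* Take representations (0.5) of $c^{-1}a$ and $c^{-1}b$, and call the solutions $a_t$ and $b_t$. They have the same length, which is at most $\tau(N)$. Both functions $\theta$ take values in $\Delta$.

Put $X_t=\mathfrak m(b_t)-\mathfrak m(a_t)$. On $|z|=r_0+1$,
$$\frac d{dt}(b_ta_t^{-1})=\frac{b_t\dot X_tja_t^{-1}}{x_\Delta-z}+O(|\Delta|).$$
On this circle $a_t$, $b_t$ and their $t$-derivatives are uniformly bounded. Integration by parts gives
$$\operatorname{dist}(a,b)\le C\{|\Delta|\tau(N)+\max_t\|X_t\|\}.$$

The matrix $X_t$ has trace zero, and $-\mathfrak m(N)\le X_t\le\mathfrak m(N)$. So $\|X_t\|^2=|\det X_t|\le\det\mathfrak m(N)$, which proves (3.8). Theorem 3.1 applied to $ca_t$ and $cb_t$ proves (3.9). The last assertion follows because $yP_0(x+iy)\to0$ uniformly in $x$. ∎

*Proof of Theorem 0.3.* Let $(a_t,\theta)$ and $(b_t,\tilde\theta)$ be two representations of $M$. Take a point $x$ at which $P(x+iy)$ is bounded; almost every point is such. Put $t(x)=|\{\theta<x\}|$ and $\tilde t(x)=|\{\tilde\theta<x\}|$.

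For $t<t(x)$ the function $a_t$ is holomorphic at $x$. Since $k(x+iy)=O(1/y)$, (1.4) gives $a_{t(x)}(x+iy)=o(y^{-1/2})$. The same holds for $b_{\tilde t(x)}$. The two sides of the identity
$$a_{t(x)}^{-1}b_{\tilde t(x)}=(a_{t(x)}^{-1}M)(b_{\tilde t(x)}^{-1}M)^{-1}$$
are holomorphic on $(x,\infty)$ and on $(-\infty,x)$, respectively. By Lemma 1.2 this function has no singular points, so it equals $I$. Hence $t(x)=\tilde t(x)$ a.e., and $\theta=\tilde\theta$ a.e.

Now fix $t$ and choose such points $x'<\theta(t)<x''$. Both $a_t$ and $b_t$ lie between $a_{t(x')}$ and $a_{t(x'')}$. So $\operatorname{dist}(a_t,b_t)\le\operatorname{osc}([x',x''])$, which can be made arbitrarily small. Thus $a_t=b_t$ for all $t$, and the Hamiltonians coincide. ∎

## The cube of divisors

In this section $M$ is inner.

**Lemma 4.1.** *Let $\Delta_1,\dots,\Delta_n$ be consecutive intervals of length $l$ in $[-r_0,r_0]$. Then $\sum_i\operatorname{osc}(\Delta_i)\to0$ as $l\to0$.*

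*Proof.* We first show that $\operatorname{osc}(\Delta)=o(l)$ as $\Delta$ shrinks to a good point $x\in\Delta$. Take any $c,c'$ as in (3.7), and put $N=c^{-1}c'$ and $z_0=x+il$. Consider
$$\tilde N(z)=c(z_0)N(z)c'(z_0)^{-1}=\{c(z_0)c(z)^{-1}\}\{c'(z)c'(z_0)^{-1}\}$$
as a function of $\zeta=(z-x)/l$. It is holomorphic for $|\zeta|>1$.

By (1.3), $\tilde N\to I$ at each nonreal $\zeta$. By (1.3), (1.6) and the averaging argument in both half-planes, $\tilde N$ is locally bounded in $1<|\zeta|<3$, uniformly in $l$. So $\tilde N\to I$ uniformly for $|\zeta|\ge2$.

The same then holds for $\tilde N(\infty)^{-1}\tilde N=c'(z_0)Nc'(z_0)^{-1}$. Therefore
$$c'(z_0)\,\mathfrak m(N)j\,c'(z_0)^{-1}=o(l).$$
This gives $\det\mathfrak m(N)=o(l^2)$. Since $\|c'(z_0)\|^2=O(1/l)$, it also gives $\tau(N)=o(1)$. The claim follows from (3.8).

Fix $\eta>0$. Consider the step function equal to $l^{-1}(\operatorname{osc}(\Delta_i)-\eta\mu(\Delta_i))_+$ on $\Delta_i$. It tends to zero a.e. By (3.9) and Harnack's inequality it is at most $C_\eta P_0(x+il)$, and these majorants converge in $L^1(-r_0,r_0)$. So its integral tends to zero. Hence $\limsup\sum_i\operatorname{osc}(\Delta_i)\le2\eta\,\mu(\mathbb R)$. ∎

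Let $a\le b$ belong to $\mathcal D(M)$, and let $\tau(a)\le t\le\tau(b)$. Apply Potapov's theorem and Theorem 0.3 to $a^{-1}b$. They show that there is exactly one $c$ such that, for some $x$,
$$a\le c\le b,\quad\tau(c)=t,\quad\Sigma(a^{-1}c)\subset(-\infty,x],\quad\Sigma(c^{-1}b)\subset[x,\infty).\tag{4.1}$$
Indeed, for such a $c$ the representations of $a^{-1}c$ and $c^{-1}b$ join into one with a monotone $\theta$. We write $c=\pi(a,b,t)$.

By (1.5), the conditions (4.1) are preserved under limits. So $\pi$ has a closed graph, and by compactness it is continuous in all three variables. In particular, $\pi(I,a,s\tau(a))$, $0\le s\le1$, contracts $\mathcal D(M)$ to a point.

Replacing $z$ by $-z$ and conjugating by $\operatorname{diag}(1,-1)$ preserves $\mathcal P$. This gives a second continuous map $\pi^*$, for which the two half-lines in (4.1) are interchanged.

**Lemma 4.2.** *Let $\Delta$ have good endpoints, and let $\Delta^\circ$ be its interior. For every $a\in\mathcal D(M)$ there are unique divisors $a_\Delta\le a\le a^\Delta$ such that $\Sigma(a_\Delta^{-1}a^\Delta)\subset\Delta$, while $a_\Delta$ and $(a^\Delta)^{-1}M$ are holomorphic on $\Delta^\circ$. They depend continuously on $a$. They do not change if $a$ is replaced by a divisor $b$ with $\Sigma(a^{-1}b)\subset\Delta$. Finally,*
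$$\Sigma(a_\Delta^{-1}a^\Delta)\cap\Delta^\circ=\Sigma(M)\cap\Delta^\circ,$$
*and $a_\Delta=a^\Delta$ exactly when this set is empty.*

*Proof.* Factor a function in $\mathcal P$ at one endpoint of $\Delta$ using (0.5). Then factor the relevant part at the other endpoint, using the representation with a nonincreasing $\theta$. This splits off a factor with singularities in $\Delta$, on whichever side we choose, and leaves a factor holomorphic on $\Delta^\circ$. Split such a factor off $a$ on the right, and off $a^{-1}M$ on the left. This proves existence.

Let $\Sigma(a^{-1}b)\subset\Delta$. For any choices of these divisors, the functions $a_\Delta^{-1}b_\Delta$ and $(a^\Delta)^{-1}b^\Delta$ are holomorphic except at the endpoints. By Lemma 1.2 they equal $I$. This proves uniqueness and invariance. Continuity again follows from the closed graph.

The last assertions follow from the factorization $M=a_\Delta\cdot a_\Delta^{-1}a^\Delta\cdot(a^\Delta)^{-1}M$ and Lemma 1.2. ∎

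We say that $a$ is *sorted on $\Delta$* if $a=\pi(a_\Delta,a^\Delta,\tau(a))$. By (4.1) and Lemma 1.2 at the endpoints, this is equivalent to the following condition:
$$\begin{gathered}\text{for some }x\in\Delta,\quad a\text{ is holomorphic on }\Delta^\circ\cap(x,\infty)\\\text{and }a^{-1}M\text{ is holomorphic on }\Delta^\circ\cap(-\infty,x).\end{gathered}\tag{4.2}$$
So the property passes from $a$ to $b$ whenever $a^{-1}b$ is holomorphic on $\Delta^\circ$.

*Proof of Theorem 0.2.* Take good points $x_0<\dots<x_n$ with $\Sigma(M)\subset(x_0,x_n)$, and put $\Delta_i=[x_{i-1},x_i]$. Let $Q$ be the set of divisors that are sorted on every $\Delta_i$.

*Step 1: $Q$ is a finite-dimensional cube.* For $(s_1,\dots,s_n)\in[0,1]^n$ put $b_0=I$ and
$$b_i=\pi\big(b_{i-1},\,b_{i-1}^{\Delta_i},\,(1-s_i)\tau(b_{i-1})+s_i\tau(b_{i-1}^{\Delta_i})\big).\tag{4.3}$$
Then $\Sigma(b_{i-1}^{-1}b_i)\subset\Delta_i$ and $(b_i)_{\Delta_i}=b_{i-1}$. So $b_i$ is sorted on $\Delta_i$, and $b_n\in Q$ by (4.2).

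Conversely, let $b\in Q$. Cut its representation (0.5) at the points $x_i$. This gives divisors $I=b_0\le\dots\le b_n=b$ with $\Sigma(b_{i-1}^{-1}b_i)\subset\Delta_i$. They are unique by Lemma 1.2. By (4.2), $b_i$ is sorted on $\Delta_i$, so it has the form (4.3).

By Lemma 4.2, the number $s_i$ is determined by $b$ if $\Delta_i^\circ$ meets $\Sigma(M)$, and it plays no role otherwise. Thus $Q$ is a cube whose dimension is the number of intervals $\Delta_i^\circ$ that meet $\Sigma(M)$.

If $\Sigma(M)$ has $d<\infty$ points, choose the $x_i$ so as to separate them. By (4.2) every divisor is then sorted, so $\mathcal D(M)=Q\cong[0,1]^d$. From now on $\Sigma(M)$ is infinite.

*Step 2: $\mathcal D(M)$ is an absolute retract.* For an interval $\Delta$ with good endpoints and $0\le s\le1$, put
$$h_s(a)=\pi\Big(a_\Delta,\ \pi\big(a,a^\Delta,(1-s)\tau(a)+s\tau(a^\Delta)\big),\ \tau(a)\Big).$$
This is a homotopy starting at the identity. It preserves $\tau$ and stays between $a_\Delta$ and $a^\Delta$. So it moves each point by at most $\operatorname{osc}(\Delta)$. The divisor $h_1(a)$ is sorted on $\Delta$, and divisors already sorted on $\Delta$ are fixed.

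Perform these homotopies in turn for $\Delta_1,\dots,\Delta_n$. By (4.2), no step destroys the sorting achieved earlier. We obtain a deformation of $\mathcal D(M)$ onto $Q$ that moves each point by at most $\sum_i\operatorname{osc}(\Delta_i)$.

For each $l$, almost every translate of $l\mathbb Z$ consists of good points. By Lemma 4.1, the deformation can therefore be made arbitrarily small.

Hanner's theorem [6] states that a compact metric space is an absolute neighborhood retract if, for every $\varepsilon>0$, its identity map is $\varepsilon$-homotopic to a map that factors through an absolute neighborhood retract. So $\mathcal D(M)$ is an absolute neighborhood retract. Since it is contractible, it is an absolute retract.

*Step 3: two maps with disjoint images.* By Toruńczyk's theorem [14], a compact absolute retract is homeomorphic to the Hilbert cube if its identity map can be approximated arbitrarily well by two maps with disjoint images.

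There are arbitrarily short intervals $\Delta$ with good endpoints such that $\Delta^\circ$ contains at least two points of $\Sigma(M)$. For such an interval and a small $s>0$, put
$$t(a)=(1-s)\tau(a)+\tfrac s2\{\tau(a_\Delta)+\tau(a^\Delta)\}.$$
Then $\tau(a_\Delta)<t(a)<\tau(a^\Delta)$. Consider the continuous maps
$$a\mapsto\pi(a_\Delta,a^\Delta,t(a)),\qquad a\mapsto\pi^*(a_\Delta,a^\Delta,t(a)).$$
For $s=0$ both are within $\operatorname{osc}(\Delta)$ of the identity. Choosing first $\Delta$ and then $s$, we make them as close to the identity as we wish.

Suppose that $b$ belongs to both images. The factors $b_\Delta^{-1}b$ and $b^{-1}b^\Delta$ are nonconstant, so both have singular points. The singular set of the first factor lies both to the left and to the right of the singular set of the second. Hence the two sets reduce to one common point. But by Lemma 4.2 the product $b_\Delta^{-1}b^\Delta$ has at least two singular points. So the images are disjoint, and $\mathcal D(M)$ is homeomorphic to the Hilbert cube. ∎

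Together with Theorem 2.1, this proves Theorem 0.1 and Corollary 0.1.
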